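# Optimal Transport with a Near-Linear Number of Row and Column Accesses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greenkhorn approximates optimal transport (OT) between measures with $n$ atoms by accessing one row or column of the cost matrix $C$ at a time, using linear memory. Lin, Ho and Jordan bounded the number of accesses by $\widetilde O(n\varepsilon^{-2})$. To our knowledge, the best later bound with near-linear memory is $\widetilde O(n\varepsilon^{-1})$, or $\widetilde O(n^{3/2})$ for uniform marginals. We reduce it to $O(n\log^6(n\|C\|_\infty/\varepsilon))$ for arbitrary marginals, with $\widetilde O(n^2)$ operations and $\widetilde O(n)$ memory. This is optimal up to logarithmic factors. We also solve the entropic regularized problem with $\widetilde O(n)$ accesses, where the dependence on both the regularization and the accuracy is polylogarithmic. Finally, we show that no ordering of exact row and column normalizations beats the bound of Lin, Ho and Jordan.

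## 1 Introduction

In many applications of OT, the cost matrix is too large to store, and its rows and columns are computed from the data when needed. Sinkhorn and Greenkhorn [1] suit this setting because they keep only two scaling vectors. Their efficiency is accordingly measured in row and column updates.

Lin, Ho and Jordan [2, Theorems 3.7 and 3.8] proved that Greenkhorn reaches marginal error $\varepsilon'$ within $O(nR/\varepsilon')$ updates, where $R$ is of order $\|C\|_\infty/\eta$ and $\eta$ is the regularization parameter. This gives an $\varepsilon$-approximate plan within $\widetilde O(n\varepsilon^{-2})$ updates. Dual extrapolation [3] reduces the count to $\widetilde O(n\varepsilon^{-1})$ and can be run in near-linear memory [4]. Recent work further studies acceleration [5] and the sharp behavior of Sinkhorn for small $\eta$ [6].

Faster rates have come with other costs. Box-constrained Newton methods [7, 8] depend logarithmically on the accuracy, but their iteration count is linear in $R$. A streaming interior-point method [9] solves the assignment problem in near-linear memory, but makes $\widetilde O(\sqrt n)$ passes over $C$. Network flow solvers need only $\widetilde O(n^2)$ or $n^{2+o(1)}$ operations [10, 11, 12, 13], but they keep data structures on all $n^2$ arcs.

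| Method, for $\lVert C\rVert_\infty=1$ | Rows and columns read | Memory |
|---|---|---|
| Greenkhorn [2] | $\widetilde O(n\varepsilon^{-2})$ | $O(n)$ |
| Accelerated Sinkhorn [2] | $\widetilde O(n^{4/3}\varepsilon^{-4/3})$ | $O(n)$ |
| Dual extrapolation [3, 4] | $\widetilde O(n\varepsilon^{-1})$ | $\widetilde O(n)$ |
| Streaming interior point, uniform marginals [9] | $\widetilde O(n^{3/2})$ | $\widetilde O(n)$ |
| Flow solvers [10–13] | $n$ | $\Omega(n^2)$ |
| **This paper** | $\widetilde O(n)$ | $\widetilde O(n)$ |

**Contributions.** We obtain a near-linear operation count, previously known with quadratic memory, under the access pattern of Greenkhorn.

1. We compute an $\varepsilon$-approximate plan from $\widetilde O(n)$ row and column accesses, in $\widetilde O(n^2)$ operations and $\widetilde O(n)$ memory (Theorem 4.5). It suffices that each access return one minimizing entry, so the algorithm is shown only $\widetilde O(n)$ entries of $C$.
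2. We solve the entropic regularized problem to marginal error $\varepsilon'$ within the same bounds (Theorem 5.4). The factor $R/\varepsilon'$ in [2, Theorem 3.7] becomes polylogarithmic.
3. We prove that every sequence of exact normalizations needs $\Omega(nR/\varepsilon')$ updates in the worst case, and that every algorithm needs $\Omega(n)$ accesses (Section 3).

Our algorithm averages dual solutions of sparse subproblems and samples constraints with probabilities that double after each violation. This pattern is due to Clarkson [14] and was used for matching by Assadi [15], whose rounds each require a full pass over the input.

The new ingredient is to record violations in a few randomly refined orderings of the rows and columns. The orderings have a short description, which bounds the sample size. They can also be updated by reading only the smaller side of each split, which bounds the number of accesses. We solve the sparse subproblems by a form of Wallacher's cycle canceling [16]. For the entropic problem, we combine a trust region in the spirit of [7, 8] with a degree-preserving sparsifier of the kind introduced in [17, 18].

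**Organization.** Section 2 fixes the problems and the access model, and Section 3 proves the lower bounds. Section 4 presents the main algorithm and applies it to OT. Section 5 treats the entropic problem, and Section 6 concludes.

**Notation.** We write $\|C\|_\infty$ for the largest entry of $C$, $\|B\|_1$ for the sum of the entries of $B\ge0$, and $t_+=\max\{t,0\}$. The notation $\widetilde O$ hides powers of a logarithmic parameter $\Lambda$, specified in each theorem. Throughout, $n\ge2$.

## 2 Problem Setup

### 2.1 OT and its entropic regularization

Let $r,c\in\mathbb R^n$ be probability vectors and let $C\ge0$, with $\|C\|_\infty$ known. A *plan* is a matrix $X\ge0$ with row sums $r$ and column sums $c$. It is *$\varepsilon$-approximate* if $\langle C,X\rangle\le\mathrm{OPT}+\varepsilon$, where OPT is the least cost of a plan.

Let $V$ be the set of $N=2n$ rows and columns, and let $\mathcal E$ be the set of arcs $e=(i,j)$ from rows to columns. For $z\in\mathbb R^V$ and any arc $a$, write $\partial_a z=z_{\mathrm{tail}(a)}-z_{\mathrm{head}(a)}$. Put $b=(r,-c)$. If $\partial_e y\le C_e$ for all $e$, then $b^\top y\le\mathrm{OPT}$.

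For $\eta>0$ and $y=(u,-v)$, define
$$B_e(y)=e^{\partial_e y-C_e/\eta},\qquad f(y)=\|B(y)\|_1-b^\top y,\qquad E(y)=\|\nabla f(y)\|_1 .$$
Thus $E(y)$ is the total $\ell_1$ error in the marginals of $B(y)$. A Greenkhorn update minimizes $f$ exactly in one coordinate. The parameter in [2] is $R=\|C\|_\infty/\eta+\log n-2\log\min_{i,j}\{r_i,c_j\}$.

### 2.2 Access model

A *scan* reads one row or one column of $C$, as a Greenkhorn update does. A *$c$-transform query* is weaker. It specifies a row $i$ and a vector $a\in(\mathbb R\cup\{-\infty\})^n$, and returns an index $j$ minimizing $C_{ij}-a_j$, together with $C_{ij}$. Column queries are symmetric.

Memory is the number of stored reals, not counting the read-only input. Arithmetic, comparisons, $\exp$, $\log$ and drawing a uniform random number each cost one operation.

### 2.3 The step problem

Both applications reduce to the following problem. Its data are:

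- lengths $\ell_e\in[\sigma,D]$ on the *hidden* arcs $\mathcal E$, where $\sigma>0$ and $\ell_e$ can be computed in constant time from $C_e$ and stored data;
- a stored set $\mathcal A$ of arcs on $V$, with lengths $\ell_a\in[\sigma,D]$ and capacities $w_a\in(0,\infty]$;
- a demand vector $\beta\in\mathbb R^V$, a tolerance $\delta>0$, and an initial flow $x^0$ on $\mathcal A$.

A *flow* is a nonnegative vector on $\mathcal A\cup\mathcal E$ that respects the capacities and has net outflow $\beta_v$ at each vertex $v$. Hidden arcs have infinite capacity. With the convention $\infty\cdot0=0$, put
$$g(z)=\beta^\top z-\sum_{a\in\mathcal A}w_a(\partial_a z-\ell_a)_+ .$$
The function $g$ is concave and $g(0)=0$. Call $z$ *feasible* if $\partial_e z\le\ell_e$ for all $e\in\mathcal E$. Every flow satisfies $\beta^\top z=\sum_a x_a\partial_a z$, so
$$g(z)\le \ell^\top x\quad\text{for every flow $x$ and every feasible $z$.}\tag{1}$$

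## 3 Lower Bounds

We first show that changing the greedy rule cannot improve the bound in [2].

**Proposition 3.1.** *Let $n$ be even, $\varepsilon'\le1/48$ and $1/\eta\ge12\log(n/\varepsilon')$. There is an instance with $\|C\|_\infty=1$ and $R=O(1/\eta)$ on which every sequence of exact row and column normalizations, started at $u=v=0$, has $E>\varepsilon'$ during its first $n/(384\eta\varepsilon')$ steps.*

*Proof.* Split the rows and the columns into two groups of size $k=n/2$ each. Let $C$ be $0$ on the two diagonal blocks and $1$ elsewhere. Put $d=4\varepsilon'$ and $c_j=1/n$. Let $r_i=(1+d)/n$ on the first group and $r_i=(1-d)/n$ on the second. With $\hat u=u+\log(nk)$, the updates are
$$\hat u_i\leftarrow\log(nr_i)-\log\Big(\frac1k\sum_j e^{v_j-C_{ij}/\eta}\Big),\qquad v_j\leftarrow-\log\Big(\frac1k\sum_i e^{\hat u_i-C_{ij}/\eta}\Big).$$
Set $\tau=12d/k\le1/k$ and $M=\log(nk)+1$. For $t\le n/(384\eta\varepsilon')=1/(4\eta\tau)$, the hypotheses give
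$$e^{2(M+\tau t)-1/\eta}\le\varepsilon'/2.\tag{2}$$

Stamp each coordinate of $(\hat u,v)$ with the time of its last update. Initially, each group has the stamps $0,-1,\dots,1-k$. We claim that a coordinate with stamp $t$ has absolute value at most $M+\tau t$. This holds initially.

At step $t$, the stamps within a group are distinct and less than $t$. The means of $e^{\text{value}}$ and of $e^{-\text{value}}$ over the group are therefore at most
$$e^{M+\tau t}\,\frac1k\sum_{a=1}^k e^{-\tau a}\le e^{M+\tau t-\tau k/4}=e^{M+\tau t-3d}.$$
The product of these two means is at least one, so their logarithms have absolute value at most $M+\tau t-3d$. By (2), the off-diagonal block changes the update by at most $d$. Since $|\log(nr_i)|\le2d$, the claim follows by induction.

The claim and (2) bound the off-diagonal mass of $B$ by $\varepsilon'/2$. The first row group and the first column group have target masses differing by $2\varepsilon'$. Hence $E\ge3\varepsilon'/2$. ∎

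**Proposition 3.2.** *An algorithm making at most $n/2$ scans returns a $1/4$-approximate plan with probability at most $4/n$ on some instance with $\|C\|_\infty=1$.*

*Proof.* Take uniform marginals, and let $C$ be zero on a random permutation and one elsewhere. Each scan reveals at most one pair of the permutation, and the revealed pairs carry mass at most $1/2$. Given the scans, the remaining pairs form a uniform matching, so the output puts expected mass at most $1/n$ on them. Success requires mass at least $1/4$ there. Apply Markov's inequality. ∎

## 4 Sampling by Random Cuts

In this section we solve the step problem to within a polylogarithmic factor, and then apply the result to OT. Fix an integer $\Lambda$ with
$$\Lambda\ge10\log_2(ND/\sigma),\qquad \ell^\top x^0\le e^\Lambda\delta,\qquad |\mathcal A|\le n\Lambda^{O(1)}.\tag{3}$$

### 4.1 Algorithmic procedure

Set
$$J=256\Lambda,\qquad K=18\Lambda J,\qquad k_*=\lceil2\log_2n\rceil,\qquad p_k=\min\{1,2^k/n^2\}.$$
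The *scales* are $\sigma,2\sigma,4\sigma,\dots$, ending with the first one that is at least $2ND$. There are at most $\Lambda$ scales, and $k_*\le\Lambda$.

For each scale $s$ we keep $J$ ordered partitions of $V$. The algorithm runs over a time interval $t\in[0,1]$ and holds a piecewise constant vector $z(t)$.

Each partition of scale $s$ has an independent Poisson process of *cuts* $(t,\theta)\in[0,1]\times\mathbb R$, with intensity $dt\,d\theta/(Ks)$. A cut replaces every class $X$ of that partition by $X\cap\{z\le\theta\}$ followed by $X\cap\{z>\theta\}$, omitting empty sets. Here $z$ is the vector held just before the cut.

An arc $(i,j)$ is *inverted* in a partition if the class of $i$ comes after the class of $j$. Once two vertices are separated, their order never changes. Let $k_s(e)$ be the number of partitions of scale $s$ in which $e$ is inverted.

> **Algorithm 1: Step.**
>
> 1. Set $H=\emptyset$, $x=x^0$ and $t=0$. Every partition has the single class $V$.
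> 2. Apply Lemma 4.1 below repeatedly, updating $x$, until either $\ell^\top x\le\delta$ or a vector $z$ is produced. In the first case, return $x$.
> 3. Hold $z(t)=z$ until the next cut that splits a class, or until $t=1$.
> 4. If a cut of scale $s$ occurred, apply it. Add each newly inverted arc $e\in\mathcal E$ with $\ell_e\le s$ to $H$, independently with probability $p_{k_s(e)}$, using the updated count. Go to line 2.
> 5. At $t=1$, return $x$ and $K^{-1}\int_0^1z(t)\,dt$.

### 4.2 Technical lemmas

We use the following result of Bernstein, Nanongkai and Wulff-Nilsen [19]. Given a digraph with $m$ arcs and integer lengths of absolute value at most $W$, a Las Vegas algorithm finds a negative cycle or single-source shortest-path distances in expected time $m\,\mathrm{polylog}(mW)$. Restarting long runs bounds its memory by the same quantity.

**Lemma 4.1.** *Let $H\subseteq\mathcal E$ and $m=|\mathcal A|+|H|$. Let $x$ be a flow on $\mathcal A\cup H$ of cost $G=\ell^\top x>0$. In expected $\widetilde O(m+n)$ operations, one can find either*

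- *a flow on $\mathcal A\cup H$ of cost at most $(1-\frac1{4m})G$, or*
- *a vector $z\in[0,2ND]^V$ with $g(z)\ge G/2$ and $\partial_ez\le\ell_e$ for all $e\in H$.*

*Proof.* Put $\mu=G/(2m)$. For each $a\in\mathcal A\cup H$, create a forward arc of length $\ell_a+\mu/(w_a-x_a)$ if $x_a<w_a$, and a backward arc of length $-\ell_a+\mu/x_a$ if $x_a>0$. Call the terms containing $\mu$ *surcharges*.

Discard arcs longer than $2ND$, and round the remaining lengths down to multiples of $\sigma/(4mN)$. Add a source joined to every vertex at length zero, and apply [19].

Suppose that a simple negative cycle is found. It contains a backward arc, whose surcharge is at least $\sigma/(2m)$ because $x_a\sigma\le G$. This is at least twice the total rounding error on the cycle. So the cost of the cycle under $\ell$ is at most $-\frac12$ times its total surcharge. If its residual capacity is $q$, the total surcharge is at least $\mu/q$. Sending $q$ units around it saves at least $\mu/2=G/(4m)$.

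Otherwise, let $z$ be the negative of the distance vector. Then $z\in[0,2ND]^V$, and $\partial z$ is at most the unrounded length on every residual arc, including the discarded ones. In particular, $\partial_az\le\ell_a$ on arcs of infinite capacity. Now
$$G-g(z)=\sum_{a\in\mathcal A\cup H}\big[x_a(\ell_a-\partial_az)+w_a(\partial_az-\ell_a)_+\big].$$
If $\partial_az\le\ell_a$, the term for $a$ is at most $\mu$ by the backward arc. Otherwise it equals $(w_a-x_a)(\partial_az-\ell_a)$, which is at most $\mu$ by the forward arc. The sum is therefore at most $G/2$. ∎

The next lemma shows that few hidden arcs are ever stored.

**Lemma 4.2.** *At the end of Algorithm 1, $\mathbb E|H|=O(n\Lambda^4)$.*

*Proof.* Fix a scale $s$. For $1\le k\le k_*$, draw in advance the coin $\xi_{e,k}\sim\mathrm{Bernoulli}(p_k)$ that is used when $k_s(e)$ reaches $k$. For any tuple $\Pi$ of $J$ ordered partitions, let $\mathcal E_k(\Pi)$ be the set of arcs with $\ell_e\le s$ that are inverted in at least $k$ members of $\Pi$.

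There are at most $N^{NJ}$ tuples. Put $L=2NJ\log N$. A sum of independent Bernoulli variables with mean $\mu$ exceeds $2\mu+L$ with probability at most $e^{-L}$. It falls below $\mu/2-L$ with probability at most $e^{-L}$. By a union bound, with probability at least $1-n^{-2}$, the following hold for all $\Pi$ and $k$:
$$\sum_{e\in\mathcal E_k(\Pi)}\xi_{e,k}\le2p_k|\mathcal E_k(\Pi)|+L,\qquad \sum_{e\in\mathcal E_{k+1}(\Pi)}\xi_{e,k}\ge\tfrac12p_k|\mathcal E_{k+1}(\Pi)|-L.\tag{4}$$
In particular, they hold for the final tuple produced by the algorithm, however it depends on the coins. Write $\mathcal E_k$ for the sets of this tuple.

Let $H_s$ be the set of arcs selected at scale $s$, including those already in $H$ when selected. Let $F$ count the inversions at scale $s$ that arcs of $H_s$ undergo after their selection.

Every $e\in\mathcal E_{k+1}$ with $\xi_{e,k}=1$ undergoes such an inversion. The second inequality in (4) thus gives $p_k|\mathcal E_{k+1}|\le2(F+L)$. Since $p_{k+1}\le2p_k$ and $p_1|\mathcal E_1|\le2$, we get $p_k|\mathcal E_k|\le4(F+L)$ for every $k\le k_*$. The first inequality in (4) now yields
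$$|H_s|\le9k_*(F+L).\tag{5}$$

After an arc $e$ is selected, Lemma 4.1 guarantees $\partial_ez(t)\le\ell_e\le s$. Its subsequent inversions at scale $s$ therefore occur at total rate at most $J/K$. Hence $\mathbb EF\le(J/K)\,\mathbb E|H_s|$.

Take expectations in (5), using $|H_s|\le n^2$ when (4) fails. Since $K\ge18k_*J$, we obtain
$$\mathbb E|H_s|\le\tfrac12\,\mathbb E|H_s|+9k_*L+1 .$$
So $\mathbb E|H_s|=O(n\Lambda^3)$. Summing over the scales proves the lemma. ∎

Next we show that the output respects every hidden arc.

**Lemma 4.3.** *The probability that Algorithm 1 returns an infeasible vector is at most $1/4$.*

*Proof.* Fix $e=(i,j)$, and define
$$\rho(t)=\int_0^t|\partial_ez|,\qquad \nu(t)=\int_0^t(\partial_ez)_+ .$$
For a scale $s$, let $S_s(t)$ be the number of its partitions in which $i$ and $j$ are separated. Both $S_s$ and $k_s(e)$ are counting processes with unit jumps. Their intensities are
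$$\frac{(J-S_s)\,|\partial_ez|}{Ks}\qquad\text{and}\qquad\frac{(J-S_s)\,(\partial_ez)_+}{Ks}.$$

If a counting process $Y$ has continuous compensator $A$, then $e^{Y-2A}$ and $e^{A/2-Y}$ are supermartingales. By the maximal inequality, except with probability $2e^{-\Lambda}$, we have for all $t$
$$S_s(t)\le\frac{2J\rho(t)}{Ks}+\Lambda,\qquad k_s(e)(t)\ge\frac{(J-S_s(t))\,\nu(t)}{2Ks}-\Lambda.\tag{6}$$
The second bound uses that $S_s$ is nondecreasing. By (3), with probability at least $3/4$, (6) holds for all arcs and scales. Assume this, and assume that the algorithm reaches line 5.

Let $T$ be the time at which $e$ enters $H$, or $T=1$ if it never does. Let $s$ be the smallest scale with
$$s\ge\max\{\ell_e,\,8\rho(T)/K\}.$$
It exists because $\rho(T)\le2ND$, and it is at most twice this maximum.

The first bound in (6) gives $S_s(T)\le J/2$. Also $k_s(e)(T)\le k_*\le\Lambda$, because $e$ enters $H$ no later than the moment this count reaches $k_*$. The second bound in (6) therefore gives
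$$\nu(T)\le\frac{8\Lambda Ks}{J}=\frac{Ks}{32}\le\max\Big\{\frac{K\ell_e}{16},\frac{\rho(T)}2\Big\}.$$
Consequently $\int_0^T\partial_ez=2\nu(T)-\rho(T)\le K\ell_e/8$. After time $T$ we have $\partial_ez\le\ell_e$. Thus $\int_0^1\partial_ez\le K\ell_e$, as required. ∎

### 4.3 Main results

**Proposition 4.4.** *Under (3), a Las Vegas algorithm returns a flow $x$ with $\widetilde O(n)$ nonzero entries, and either*

- *$\ell^\top x\le\delta$, or*
- *$\ell^\top x>\delta$ and it also returns a feasible $z$ with $g(z)\ge\ell^\top x/(2K)$.*

*It uses $\widetilde O(n)$ memory and, in expectation, $\widetilde O(n^2)$ operations and $O(n\Lambda^3)$ scans. If $\ell_e=C_e-\partial_ey+\sigma$ for a stored $y$, the scans can be replaced by $O(n\Lambda^4)$ $c$-transform queries.*

*Proof.* Restart Algorithm 1 if $|H|$ exceeds four times the bound in Lemma 4.2. Also restart it if the returned vector is infeasible, which $n$ scans or queries detect. Each attempt succeeds with probability at least $1/2$.

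The cost of $x$ only decreases. So every $z(t)$ satisfies $g(z(t))\ge\ell^\top x/2$ for the final $x$. Concavity and $g(0)=0$ give the bound on the returned vector.

Each partition undergoes at most $N-1$ effective cuts, so there are $O(n\Lambda^2)$ in total. The effective thresholds of a partition form the set $\bigcup_X[\min_Xz,\max_Xz)$. Hence the next effective cut can be sampled in $\widetilde O(n)$ operations. We store each partition as an array of ranks, from which any $k_s(e)$ is computed in $O(J)$ operations.

When a class splits, the newly inverted arcs join rows in its upper part to columns in its lower part. We enumerate them by scanning the relevant rows or columns of the smaller part. In each partition, a vertex lies in the smaller part at most $\log_2N$ times. This gives $O(n\Lambda^3)$ scans, each with $\widetilde O(n)$ further operations.

To replace such a scan by queries, first toss the coins, which does not require knowing $C$. Then restrict attention to the newly inverted arcs outside $H$ whose coins succeeded. Repeatedly query the shortest remaining one, until its length exceeds $s$. Every query except the last adds an arc to $H$, so there are $O(n\Lambda^4)$ queries in all.

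Finally, $m=\widetilde O(n)$ throughout. By (3), Lemma 4.1 improves the flow $O(m\Lambda)$ times. It produces a vector at most once initially and once per effective cut. These $\widetilde O(n)$ calls cost $\widetilde O(n)$ each. ∎

We now apply the proposition to OT. Let $0<\varepsilon\le\|C\|_\infty$, and let $\Lambda$ be an integer equal to a sufficiently large constant times $\log(n\|C\|_\infty/\varepsilon)$, up to rounding.

> **Algorithm 2: Approximating OT.** Set $y=0$ and $\sigma=\varepsilon/(4K)$. Let $x^0$ be the northwest-corner plan, and let $\mathcal A$ be its support, with infinite capacities. Repeat:
>
> 1. Set $y_j\leftarrow\max_i(y_i-C_{ij})$ for all columns. Then set $y_i\leftarrow\min_j(C_{ij}+y_j)$ for all rows.
> 2. Apply Proposition 4.4 with $\beta=b$, $\delta=\varepsilon$ and $\ell_e=C_e-\partial_ey+\sigma$.
> 3. If $\ell^\top x\le\varepsilon$, output $x$. Otherwise add $z$ to $y$, and subtract $\sigma$ from every row coordinate.

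**Theorem 4.5.** *Algorithm 2 returns an $\varepsilon$-approximate plan with $\widetilde O(n)$ nonzero entries. It uses $\widetilde O(n)$ memory and, in expectation, $\widetilde O(n^2)$ operations and*
$$O\!\left(n\log^6\frac{n\|C\|_\infty}{\varepsilon}\right)$$
*scans. The scans can be replaced by $O(n\log^7(n\|C\|_\infty/\varepsilon))$ $c$-transform queries.*

*Proof.* Lines 1 and 3 preserve $\partial_ey\le C_e$, and line 1 does not decrease $b^\top y$.

After line 1, any two column coordinates differ by at most $\|C\|_\infty$, and every row has a tight arc. Hence $0\le C_e-\partial_ey\le2\|C\|_\infty$. We may therefore take $D=3\|C\|_\infty$, and (3) holds.

All arcs go from rows to columns, so every flow $x$ is a plan. It satisfies
$$\ell^\top x=\langle C,x\rangle-b^\top y+\sigma .$$
Thus $\ell^\top x\le\varepsilon$ implies $\langle C,x\rangle\le\mathrm{OPT}+\varepsilon$.

Otherwise, $\ell^\top x\ge\max\{\varepsilon,\mathrm{OPT}-b^\top y\}$. Line 3 then increases $b^\top y$ by at least
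$$\frac{\ell^\top x}{2K}-\sigma\ \ge\ \frac{\max\{\varepsilon,\ \mathrm{OPT}-b^\top y\}}{4K}.$$
The gap $\mathrm{OPT}-b^\top y$ starts at no more than $\|C\|_\infty$ and stays nonnegative. So there are $O(K\Lambda)=O(\Lambda^3)$ rounds. Proposition 4.4 bounds the cost of each. ∎

**Remark 4.6.** Suppose that the costs are integers and the marginals are multiples of $1/M$. Take $\varepsilon=1/(2M)$, and cancel cycles in the support of the output without increasing its cost. The resulting plan has entries that are multiples of $1/M$, so it is exactly optimal. In particular, a maximum bipartite matching can be found with $\widetilde O(n)$ $c$-transform queries. These are the demand queries of Nisan [20], except that we allow them on both sides of the graph.

## 5 The Entropic Regularized Problem

Let $0<\varepsilon'\le1$ and $\kappa=\|C\|_\infty/\eta$. As in [2], replace $(r,c)$ by its mixture with the uniform marginals, with weight $\varepsilon'/8$ on the latter. This changes $E$ by at most $\varepsilon'/2$. It therefore suffices to reach $E\le\varepsilon'/2$ under the assumption $r_i,c_j\ge\varepsilon'/(8n)$.

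Let $\Gamma$ be a sufficiently large constant times $\log(n(2+\kappa)/\varepsilon')$. Put $\omega=e^{-\Gamma}$, and let $\Lambda$ be an integer of order $\Gamma$, with a sufficiently large constant. For a matrix $A\ge0$, define
$$Q_A(z)=\sum_eA_e\min\{1,(\partial_ez)^2\}.$$

### 5.1 Properties of the dual objective

Let $y^0$ have row coordinates $-2\log n$ and column coordinates $0$. Put
$$D_0=(1+2\log n+2\kappa)(8n/\varepsilon')^2 .$$

**Lemma 5.1.** *The function $f$ has a minimizer $y^\star$. Suppose that $f(y)\le f(y^0)$, and write $\mathrm{gap}=f(y)-f(y^\star)$. Then:*

1. *$|\partial_ey|\le D_0$ for all $e$, $\|B(y)\|_1\le2D_0$, and $\mathrm{gap}\le D_0$.*
2. *$Q_{B(y)}(y^\star-y)\le4\,\mathrm{gap}$.*
3. *If $E(y)>\varepsilon'/2$, then $\mathrm{gap}\ge\delta_0:=\varepsilon'^2/96$.*

*Proof.* We have $b^\top y=\sum_{ij}r_ic_j\,\partial_{ij}y$ and $e^{t-\kappa}-t\ge|t|-2\kappa$. Therefore
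$$f(y)\ge\sum_{ij}r_ic_j|\partial_{ij}y|-2\kappa .$$
Together with $f(y^0)\le1+2\log n$, this proves the existence of $y^\star$ and part 1.

Put $t_e=\partial_e(y^\star-y)$. Since $B(y^\star)$ is a plan,
$$\mathrm{gap}=\sum_eB_e(y)\,(1-e^{t_e}+t_ee^{t_e}).$$
Part 2 follows from $1-e^t+te^t\ge\frac14\min\{1,t^2\}$.

For part 3, move by $-\tau\,\mathrm{sign}\nabla f(y)$, with $\tau=E/(8(1+E))$. Use $e^t\le1+t+t^2$ for $|t|\le1$, and $\|B(y)\|_1\le1+E$. The objective decreases by at least $\tau E-4\tau^2(1+E)=E^2/(16(1+E))$. This is at least $\delta_0$. ∎

### 5.2 A sparse model of the objective

For $\zeta\in\mathbb C^V$ with $|\zeta_v|=1$ for all $v$, define
$$\Phi_A(\zeta)=\sum_{ij}A_{ij}(1-\zeta_i\overline{\zeta_j}),\qquad\text{so that}\qquad \operatorname{Re}\Phi_A(\zeta)=\tfrac12\sum_{ij}A_{ij}|\zeta_i-\zeta_j|^2 .$$
The next lemma is a streaming form of the sparsification in [17, 18]. We prove the version that we need.

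**Lemma 5.2.** *Let the nonzero entries of $A\ge0$ lie in $[\omega,1/\omega]$, and let $\Lambda^{-O(1)}\le\gamma\le1/10$. One pass over $A$, with $\widetilde O(n^2)$ operations and $\widetilde O(n)$ memory, produces with probability at least $1/2$ a matrix $\widetilde A\ge0$ with the following properties. It has $\widetilde O(n)$ nonzero entries, its support is contained in that of $A$, and for all $\zeta$,*
$$|\Phi_{\widetilde A}(\zeta)-\Phi_A(\zeta)|\le\gamma\min\{\operatorname{Re}\Phi_A(\zeta),\operatorname{Re}\Phi_{\widetilde A}(\zeta)\}+\omega.\tag{7}$$

*Proof.* If $\Lambda>n$, store $A$ itself. Otherwise, we first show how to reduce a stored matrix with $m$ entries in $\widetilde O(m)$ operations.

*Decomposition.* Group the entries into $O(\Lambda)$ classes whose weights agree within a factor of two. The expander decomposition of [21] partitions the vertices of a graph, in near-linear time and with high probability, into induced subgraphs of conductance $1/\mathrm{polylog}\,n$ that contain at least half of the edges. Apply it repeatedly to the leftover edges of each class. This partitions the entries into pieces, with each vertex in $\widetilde O(1)$ pieces. By Cheeger's inequality, every weighted piece has normalized spectral gap at least some $\lambda=1/\mathrm{polylog}\,n$.

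*Sampling.* Consider one piece, again denoted by $A$, with weighted degrees $d_v$ and degree matrix $\mathsf D$. For a small $\vartheta$ chosen below, let $k=O(\Lambda/\vartheta^2)$. Keep each entry independently with probability
$$p_{ij}=\min\{1,\ kA_{ij}(1/d_i+1/d_j)\},$$
and divide the kept entries by $p_{ij}$. Call the result $A'$. In expectation it has at most $k$ entries per vertex.

A kept entry with $p_{ij}<1$ has weight at most $\min\{d_i,d_j\}/k$. The normalized summands therefore have norm and total variance at most $1/k$. The scalar and matrix Bernstein inequalities [22] give, with high probability,
$$|d'_v-d_v|\le\vartheta d_v,\qquad \|\mathsf D^{-1/2}(A'-A)\mathsf D^{-1/2}\|\le\vartheta ,$$
where matrices are identified with symmetric adjacency matrices. For $\vartheta\le\lambda/10$, the sample has spectral gap at least $\lambda/3$.

*Restoring the degrees.* Let $\chi_v=d_v-d'_v$ on rows and $\chi_v=d'_v-d_v$ on columns, so that $\sum_v\chi_v=0$. Let $L'$ be the Laplacian of $A'$, and let $P=I-\frac12\mathsf D'^{-1}L'$ be its lazy random walk. For $T=O(\Lambda/\lambda)$, set
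$$\psi=\tfrac12\sum_{t=0}^{T-1}P^t\mathsf D'^{-1}\chi,\qquad \widetilde A_{ij}=A'_{ij}(1+\psi_i-\psi_j).$$
Since $P$ is stochastic, $\|\psi\|_\infty\le T\vartheta$. We take $T\vartheta\le1/4$, so that $\widetilde A\ge A'/2$.

Put $M=\widetilde A-A$. Up to signs, its row and column sums are the entries of $\chi-L'\psi=\mathsf D'P^T\mathsf D'^{-1}\chi$. By the spectral gap, their total absolute value is at most $\omega^3$ when the constant in $T$ is large enough. Moreover, $|\widetilde A-A'|\le2T\vartheta A'$ entrywise, so
$$\|\mathsf D^{-1/2}M\mathsf D^{-1/2}\|\le4T\vartheta .$$

Let $\mu$ be the $d$-weighted mean of $\zeta$ on the piece. The difference between $\zeta_i\overline{\zeta_j}-1$ and $(\zeta_i-\mu)\overline{(\zeta_j-\mu)}$ is a bounded function of $i$ plus a bounded function of $j$. Hence
$$|\Phi_{\widetilde A}-\Phi_A|\le2T\vartheta\sum_vd_v|\zeta_v-\mu|^2+O(\omega^3)\le\frac{4T\vartheta}{\lambda}\operatorname{Re}\Phi_A+O(\omega^3).\tag{8}$$

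*Streaming.* Read $A$ in blocks of $\widetilde O(n)$ entries. Merge and reduce the blocks along a binary tree, keeping $O(\log n)$ blocks at a time. The weights remain in a range with $O(\Lambda)$ classes.

Choose $\vartheta$ so that $4T\vartheta/\lambda$ is a small constant times $\gamma/\log n$. Inequality (8) adds over pieces and blocks. It also shows that $\operatorname{Re}\Phi$ changes by at most a constant factor over all $O(\log n)$ levels, up to the additive errors. Summing over the levels gives (7), since the additive errors total at most $\omega$. ∎

The next lemma converts (7) into a bound for the exponential objective. Its error term stays bounded when $\partial_ez$ is very negative. This permits long steps, and it is the reason that no factor of $R$ appears.

**Lemma 5.3.** *There is an absolute constant $c_1$ such that, if (7) holds and $\partial_ez\le1$ on the support of $A$, then*
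$$\Big|\sum_e(\widetilde A_e-A_e)(e^{\partial_ez}-1)\Big|\le c_1\big(\gamma\min\{Q_A(z),Q_{\widetilde A}(z)\}+\omega\big).$$

*Proof.* Fix a Schwartz function $F$ with $F(t)=e^t$ for $t\le1$. Write $F(t)=\int\widehat F(\xi)e^{\mathrm i\xi t}\,d\xi$. Since $F(0)=1$,
$$F(t)-1=\int\widehat F(\xi)(e^{\mathrm i\xi t}-1)\,d\xi .$$
Apply (7) with $\zeta_v=e^{\mathrm i\xi z_v}$, using
$$|\zeta_i-\zeta_j|^2\le(4+\xi^2)\min\{1,(z_i-z_j)^2\}.$$
Then integrate against $|\widehat F(\xi)|$. ∎

We also need a piecewise linear approximation of $h(t)=e^t-1-t$. Let $\pi$ be the maximum of the asymptote $-1-t$ and the tangents to $h$ at $0$ and at the points $\pm\omega(1+\gamma)^k$, $k\ge0$, that lie in $[-\Gamma,2]$. Taylor's theorem gives an absolute constant $c_2$ with
$$0\le h(t)-\pi(t)\le c_2\gamma\min\{1,t^2\}+\omega\qquad(t\le1).\tag{9}$$
The function $\pi$ is convex and vanishes on $[-\omega/3,\omega/3]$. It is therefore a sum of $\widetilde O(1)$ terms $w(\pm t-a)_+$, with $w>0$ and $a\in[\omega/3,\Gamma+2]$.

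### 5.3 Main result

Let $\gamma$ be a sufficiently small constant divided by $\Gamma$, and put $D=4D_0+\Gamma+2$.

> **Algorithm 3: Entropic regularized OT.** Start at $y=y^0$. While $E(y)>\varepsilon'/2$:
>
> 1. Let $A$ consist of the entries of $B(y)$ that are at least $\omega$. Compute $\widetilde A$ by Lemma 5.2. Repeat this line if $\widetilde A$ exceeds its size bound or $\|\widetilde A\|_1>3D_0$.
> 2. Form the step problem with hidden lengths $\ell_e=\max\{1,-\Gamma^{-1}\log B_e(y)\}$ and objective
> $$g(z)=b^\top z-\sum_e\widetilde A_e\big(\partial_ez+\pi(\partial_ez)\big).$$
> Each term of $\pi$ gives a stored arc. Add arcs of length $D$ and infinite capacity in both directions between one fixed vertex and all others, and route the initial flow on them.
> 3. Apply Proposition 4.4 with $\sigma=\omega/3$ and $\delta=\delta_0/(4\Gamma)$. If it returns $z$ and $f(y+z/2)<f(y)$, replace $y$ by $y+z/2$.

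**Theorem 5.4.** *For any marginals and any $\eta>0$, Algorithm 3 returns $y$ whose marginal error for the original marginals is at most $\varepsilon'$. It uses $\widetilde O(n)$ memory and, in expectation, $\widetilde O(n^2)$ operations and*
$$O\!\left(n\log^7\frac{n(2+\|C\|_\infty/\eta)}{\varepsilon'}\right)$$
*scans.*

*Proof.* The objective never increases, so Lemma 5.1 applies throughout and (3) holds. Consider an iteration in which (7) holds. Taking $\zeta=1$ on rows and $\zeta=-1$ on columns shows that $\widetilde A$ passes the test $\|\widetilde A\|_1\le3D_0$.

Define the true and modeled decreases
$$\Delta(z)=f(y)-f(y+z),\qquad \widetilde\Delta(z)=b^\top z-\sum_e\widetilde A_e(e^{\partial_ez}-1).$$
Let $z$ be feasible. On the support of $A$ we have $\partial_ez\le1$. Elsewhere, $B_ee^{\partial_ez}\le B_e^{1-1/\Gamma}\le e\omega$. For feasible $z$ that respect the arcs of length $D$, Lemma 5.3 and (9) therefore give
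$$|\Delta(z)-\widetilde\Delta(z)|\le c_1\gamma\min\{Q_A(z),Q_{\widetilde A}(z)\}+\mathrm{err},\tag{10}$$
$$0\le g(z)-\widetilde\Delta(z)\le c_2\gamma Q_{\widetilde A}(z)+\mathrm{err}.\tag{11}$$
Here $\mathrm{err}=O(\omega(n^2+D_0))$. By the choice of $\Gamma$, it is smaller than any prescribed constant multiple of $\delta_0/(K\Gamma)$.

We first show that the model admits a good step. Put $z^\circ=(y^\star-y)/\Gamma$. The entries of $B(y^\star)$ are at most one, so $\partial_e(y^\star-y)\le-\log B_e(y)$. Thus $z^\circ$ is feasible. Its coordinates differ by at most $4D_0\le D$.

By convexity, $\Delta(z^\circ)\ge\mathrm{gap}/\Gamma$. By Lemma 5.1, $Q_A(z^\circ)\le4\,\mathrm{gap}$ and $\mathrm{gap}\ge\delta_0$. Hence (10) and (11) give
$$g(z^\circ)\ge\frac{\mathrm{gap}}{\Gamma}-4c_1\gamma\,\mathrm{gap}-\mathrm{err}\ge\frac{\mathrm{gap}}{2\Gamma}>\delta .$$
By (1), every flow costs at least $\mathrm{gap}/(2\Gamma)$. So Proposition 4.4 returns a feasible $z$ with
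$$g(z)\ge\frac{\mathrm{gap}}{4K\Gamma}.$$

Next we transfer this gain to $f$. Since $(e^{t/2}-1)^2\ge\frac17\min\{1,t^2\}$,
$$\widetilde\Delta(z/2)=\tfrac12\widetilde\Delta(z)+\tfrac12\sum_e\widetilde A_e(e^{\partial_ez/2}-1)^2\ge\tfrac12\widetilde\Delta(z)+\tfrac1{14}Q_{\widetilde A}(z).$$
Apply (10) to $z/2$ and (11) to $z$. For small $\gamma$, we obtain
$$\Delta(z/2)\ge\tfrac12g(z)+\big(\tfrac1{14}-(c_1+c_2)\gamma\big)Q_{\widetilde A}(z)-2\,\mathrm{err}\ge\frac{\mathrm{gap}}{10K\Gamma}.$$

Each attempt at line 1 therefore leads, with probability at least $1/2$, to a decrease of the gap by the factor $1-1/(10K\Gamma)$. By Lemma 5.1, the expected number of attempts is $O(K\Gamma\log(D_0/\delta_0))=O(\Lambda^4)$. Computing $\widetilde A$, $f$ and $E$ takes $O(n)$ scans per attempt. Proposition 4.4 takes $O(n\Lambda^3)$ more. The stated bounds follow. ∎

## 6 Conclusion

Exact row and column normalization needs $\Theta(nR/\varepsilon')$ updates in the worst case. With the same access to the cost matrix and near-linear memory, $\widetilde O(n)$ accesses suffice, both for OT and for its entropic regularization. For OT, Proposition 3.2 shows that this is optimal up to logarithmic factors.

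The algorithms are randomized, their logarithmic factors are large, and we have not tested them numerically or analyzed their bit precision. We do not know whether the dependence on $\log(1/\varepsilon)$ can be removed from the number of accesses for arbitrary real data. Our method also needs both rows and columns, so it leaves open Nisan's question [20] about near-linear bounds with one-sided demand queries.

## References

1. J. Altschuler, J. Weed and P. Rigollet. Near-linear time approximation algorithms for optimal transport via Sinkhorn iteration. NeurIPS, 2017.
2. T. Lin, N. Ho and M. I. Jordan. On the efficiency of entropic regularized algorithms for optimal transport. arXiv:1906.01437.
3. A. Jambulapati, A. Sidford and K. Tian. A direct $\widetilde O(1/\epsilon)$ iteration parallel algorithm for optimal transport. NeurIPS, 2019.
4. S. Assadi, A. Jambulapati, Y. Jin, A. Sidford and K. Tian. Semi-streaming bipartite matching in fewer passes and optimal space. SODA, 2022.
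5. L. Chen and Z. Xu. Accelerating Sinkhorn for entropy-regularized optimal transport. arXiv:2605.30267.
6. G. Wang. Effective dynamics of the Sinkhorn algorithm in the regime of low entropy regularization. arXiv:2607.00665.
7. M. B. Cohen, A. Mądry, D. Tsipras and A. Vladu. Matrix scaling and balancing via box constrained Newton's method and interior point methods. FOCS, 2017.
8. Z. Allen-Zhu, Y. Li, R. Oliveira and A. Wigderson. Much faster algorithms for matrix scaling. FOCS, 2017.
9. S. C. Liu, Z. Song, H. Zhang, L. Zhang and T. Zhou. Space-efficient interior point method, with applications to linear programming and maximum weight bipartite matching. ICALP, 2023.
10. J. van den Brand et al. Bipartite matching in nearly-linear time on moderately dense graphs. FOCS, 2020.
11. L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg and S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS, 2022.
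12. B. Haeupler, Y. Jiang and T. Saranurak. Combinatorial minimum cost flow in almost-linear time on dense graphs. arXiv:2610.32556.
13. Maximum flow and minimum-cost flow in near-linear time. Preprint, arXiv:2612.21496.
14. K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. Journal of the ACM, 1995.
15. S. Assadi. A simple $(1-\varepsilon)$-approximation semi-streaming algorithm for maximum (weighted) matching. SOSA, 2024.
16. C. Wallacher. A generalization of the minimum-mean cycle selection rule in cycle canceling algorithms. Technical report, TU Braunschweig, 1991.
17. M. B. Cohen et al. Almost-linear-time algorithms for Markov chains and new spectral primitives for directed graphs. STOC, 2017.
18. A. Ahmadinejad, J. Peebles, E. Pyne, A. Sidford and S. Vadhan. Singular value approximation and sparsifying random walks on directed graphs. FOCS, 2023.
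19. A. Bernstein, D. Nanongkai and C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS, 2022.
20. N. Nisan. The demand query model for bipartite matching. SODA, 2021.
21. T. Saranurak and D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA, 2019.
22. J. A. Tropp. User-friendly tail bounds for sums of random matrices. Foundations of Computational Mathematics, 2012.
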